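# The phase transition at α = 1 in the unregularized Hastings–Levitov model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Hastings–Levitov model HL(α), with slit particles and no regularization, has a phase transition at α = 1. For 0 < α < 1 the $n$-particle cluster has radius $n^{1/\alpha+o(1)}$ and the particle capacities tend to zero. For α > 1 the growth exponent is strictly larger than $1/\alpha$, macroscopic particles appear, and the clusters do not converge to discs.

## 1. Introduction

Let $F_t(z)=e^tz+O(1)$ map $\{|z|>1\}$ conformally onto itself minus a radial slit at $1$. Fix $\alpha>0$ and $c\in(0,1]$. Let $\theta_1,\theta_2,\dots$ be independent uniform angles, with filtration $(\mathcal F_n)$. The model HL(α) is given by $\Phi_0(z)=z$ and
$$c_n=c\,|\Phi_{n-1}'(e^{i\theta_n})|^{-\alpha},\qquad \Phi_n(z)=\Phi_{n-1}\big(e^{i\theta_n}F_{c_n}(e^{-i\theta_n}z)\big).$$
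The cluster $K_n$ is the complement of the image of $\Phi_n$. Its logarithmic capacity $R_n=e^{c_1+\dots+c_n}$ is comparable to its diameter. We call $c_n$ the capacity of particle $n$. Put $\tau(R)=\min\{n:R_n\ge R\}$ and $n_T=\tau(e^T)$.

Hastings and Levitov [HL] predicted a transition at α = 1, with disc-like growth below it but not above it. Disc-like growth corresponds to the law $R_n^\alpha\approx1+\alpha cn$. The problem is stated as open in [JST15].

**Previous results.** The case α = 0 has no feedback and is well understood [RZ, JST12, NT, Si, BGV]. For α > 0, the growth and shape theorems that I know concern modified models.

- Rohde and Zinsmeister [RZ] estimated growth rates in a regularized model.
- Johansson Viklund, Sola and Turner [JST15] evaluated the derivative at $e^{\sigma+i\theta_n}$. For $\sigma\gg(\log(1/c))^{-1/2}$ they obtained discs for every α. Liddle and Turner [LT] studied long times under strong regularization.
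- The strongest result is due to Norris, Silvestri and Turner [NST]. They prove convergence to discs for α < 1 when $\sigma\ge c^{1/2-\varepsilon}$, and for α = 1 with larger σ. This regularization is still much coarser than the particle size $\sqrt c$.
- Sola, Turner and Viklund [STV] proved a transition in the ancestry of a different model, with constant capacities and biased angles. They note that without regularization even the total capacity of HL(α) is not controlled.

The following theorems concern the model with $\sigma=0$.

**Theorem 1.** Let $0<\alpha<1$. There is $C=C(\alpha)$ such that:

(a) For every $c$, almost surely, for all large $n$,
$$\frac{cn}{\log^4n}\le R_n^\alpha\le cn\,e^{C\sqrt{\log n}},\qquad c_n\le n^{-(1-\alpha)/3}.$$

(b) For every $T>0$, with probability tending to one as $c\to0$,
$$e^{-C\sqrt{\log(1/c)}}\le c\,n_T\le\log^4(1/c),\qquad \max_{n\le n_T}c_n\le c^{(1-\alpha)/3}.$$

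**Theorem 2.** Let $\alpha>1$.

(a) For every $c$, almost surely,
$$\liminf_{n\to\infty}\frac{\log R_n}{\log n}\ge\min\Big(1,\frac2\alpha\Big)>\frac1\alpha,\qquad \sup_nc_n=\infty.$$

(b) For every $T>0$,
$$\lim_{\varepsilon\to0}\ \liminf_{c\to0}\ \mathbb P\Big(\max_{n\le n_T}c_n\ge\varepsilon\Big)=1.$$
Moreover $\mathbb P(n_T\le c^{-b})\to1$ as $c\to0$, for every $b>\max(1/\alpha,1/2)$.

**Corollary.** For α > 1 the clusters do not converge to discs in either regime. Almost surely, $K_n/R_n$ has a line segment as a Hausdorff limit point. If $\beta_n$ is the coefficient of $1/z$ in $\Phi_n/R_n$, which vanishes for a disc, then $\max_{n\le n_T}|\beta_n|$ stays bounded away from zero in probability as $c\to0$.

*Proof.* Koebe's theorem and the maximum principle give $|\Phi_{n-1}(z)/R_{n-1}-z|\le5$. Hence $K_n/R_n$ is within $O(e^{-c_n})$ of a segment of length $4$. Expanding at infinity gives $\beta_n=e^{-2c_n}\beta_{n-1}+e^{2i\theta_n}(1-e^{-2c_n})$. Now apply Theorem 2. ∎

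In particular, slit HL(2) grows polynomially faster than Kesten's bound $n^{2/3}$ for diffusion-limited aggregation [Ke].

**What is not proved.** Theorem 1 gives the predicted exponent, but not convergence of the shape to a disc. The case α = 1 is not treated. Theorem 2 uses the sharp tips of slits, and says nothing about smooth particles or regularized models.

**Method.** We start from the idea of Johansson, Sola and Turner [JST12]: view the cluster as a Loewner chain driven by point masses, and study the flow of harmonic measure on its boundary by martingale methods. They used the flow itself, for α = 0. We use its spatial derivative, which determines both the chance that a boundary point is hit and the size of the particle placed there.

The crossing argument in Section 4 is a multiscale relative of Kesten's. The local particle scale there is inspired by the regularizations in [CM, RZ]. Zeros of $\Phi_n'$ at tips also drive the result of [STV].

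## 2. Preliminaries

Constants $C$, and those implicit in $\asymp$, depend only on α and other fixed exponents. They never depend on $c$.

### The flow

We work in the unit disc $\mathbb D$, replacing $\theta_n$ by $-\theta_n$. Set
$$\varphi_n(u)=\Phi_n(1/u),\quad M_n(u)=|u^2\varphi_n'(u)|,\quad M_n[x]=M_n(e^{ix}),\quad a_n(u)=\frac{1-|u|}{M_n(u)}.$$
Thus $c_{n+1}=cM_n[\theta_{n+1}]^{-\alpha}$. With $J(u)=(1+u)^2/u$, we have $\varphi_n=\varphi_{n-1}\circ f_n$, where
$$J(e^{-i\theta_n}f_n(u))=e^{c_n}J(e^{-i\theta_n}u).$$
Define $d_n\in(0,\pi)$ by $\cos^2(d_n/2)=e^{-c_n}$. The map $f_n$ sends the arc $|x-\theta_n|<d_n$ onto the two sides of a radial slit, and sends $e^{i\theta_n}$ to its tip. Both $d_n$ and the slit length are $\asymp\min(1,\sqrt{c_n})$.

A *point of particle $p$* is an angle $x$ in this arc at time $p$. The initial circle counts as particle $0$.

Put $\xi_t=\theta_n$ for $\log R_{n-1}<t\le\log R_n$. Preimages of interior points and of boundary points follow the Loewner flows
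$$\dot u=u\,\frac{e^{i\xi}+u}{e^{i\xi}-u},\qquad \dot x=\cot\frac{x-\xi}2 .$$
If an angle $x$ at time $p$ has moved to $x_n$ at time $n$, its *screening factor* is
$$D_{p,n}(x)=\frac{M_n[x_n]}{M_p[x]}=\Big(\frac{dx_n}{dx}\Big)^{-1}=\exp\int\tfrac12\Big(1+\cot^2\frac{x_t-\xi_t}2\Big)dt\ \ge1 .$$
Solving the flow shows that a particle of capacity $c'$, landing at angular distance $r$ from the point, multiplies $D$ by
$$\Big(1+\frac{e^{c'}-1}{\sin^2(r/2)}\Big)^{1/2}.\tag{1}$$
All but finitely many angles at time $n$ come from a unique point of a unique particle $p\le n$. We ignore the null event of landing exactly on a tip or a base.

### Distortion estimates

Let $\operatorname{rad}_n=\max_{K_n}|z|$. Let $G_n(\zeta)=-\log|\varphi_n^{-1}(\zeta)|$ be the Green function, set to zero on $K_n$. The following bounds are classical [Po]:
$$R_n\le\operatorname{rad}_n\le4R_n,\qquad \log\frac{|\zeta|}{\operatorname{rad}_n}\le G_n(\zeta)\le\log\frac{|\zeta|+\operatorname{rad}_n}{R_n},\qquad 1-|u|^2\le\frac{M_n(u)}{R_n}\le\frac1{1-|u|^2}.\tag{2}$$
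We use Koebe's distortion theorem in the form
$$a_n(v)\le C\Big(\frac{|1-\bar uv|}{1-|u|}\Big)^4a_n(u).\tag{3}$$
For small $|1-\bar uv|$, apply that theorem in a lens $\mathbb D\cap B(e^{ix},1)$, which avoids the pole. Otherwise (3) follows from (2).

Suppose $B(\zeta,r)$ misses $K_n$ and $|\zeta'-\zeta|\le(1-t)r$. Let $u,u'$ be the preimages of $\zeta,\zeta'$, and let $y=1-|u|$. Their hyperbolic distance is at most $\log(2/t)$. Together with Harnack's inequality, this gives
$$1-|u'|\ge ty/4,\qquad |u-u'|\le|1-\bar uu'|\le Cy/t,\qquad t/2\le G_n(\zeta')/G_n(\zeta)\le2/t.\tag{4}$$
Taking $\zeta'$ on the next particle, we obtain
$$\operatorname{dist}(\zeta,K_{n+1})\le(1-t)\operatorname{dist}(\zeta,K_n)\ \Longrightarrow\ |e^{i\theta_{n+1}}-u|\le Cy/t\ \text{ and }\ c_{n+1}\ge(ty)^2/C.\tag{5}$$

Finally, let $\psi=\varphi_p^{-1}\circ\varphi_n$ and $w=\psi(u)$. Put $\psi^\#=|\psi'(u)|(1-|u|^2)/(1-|w|^2)\le1$. The classical univalent refinement of Julia's lemma says
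$$\frac{|e^{ix}-w|^2}{1-|w|^2}\le D_{p,n}(x)\sqrt{\psi^\#}\ \frac{|e^{ix_n}-u|^2}{1-|u|^2}.\tag{6}$$
To check it, normalize by Möbius maps so that $u=w=0$ and both boundary points are $1$. Koebe's growth theorem gives $|\psi(r)|/|1-\psi(r)|^2\le|\psi'(0)|\,r/(1-r)^2$. Then let $r\to1$.

### Two lemmas

**Lemma 3.** For each $p\ge1$ there is $b_p\ge R_p$ with the following properties. Write $x=\theta_p+y$, where $0<|y|<d_p$.

(a) $M_p[x]\ge2b_p|\sin y|$. If $|y|\le d_p/2$, then also $M_p[x]\le8b_p|\sin y|$.

(b) If $s\le1$ is at least the length of the $p$-th slit, then $M_{p-1}((1-s)e^{i\theta_p})\le2b_ps$.

(c) Put $\lambda_p(x)=\min(|y|,d_p-|y|)$. Then $M_p\asymp M_p[x]$ on $\mathbb D\cap B(e^{ix},\eta_0\lambda_p(x))$, where $\eta_0$ is a small absolute constant.

*Proof.* Take $\theta_p=0$. The function $\chi(t)=\varphi_{p-1}(J^{-1}(t+4))$ is univalent on $\mathbb C\setminus(-\infty,0]$. Koebe's theorem for $\chi(w^2)$ on the right half-plane gives $|1+t\chi''/\chi'|\le1$ for $t>0$. So $|\chi'(t)|$ decreases to $R_{p-1}$, while $t^2|\chi'(t)|$ increases.

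We have $\varphi_p=\chi(e^{c_p}J-4)$ and $|u^2J'(u)|=|1-u^2|$. The point $e^{iy}$ corresponds to $t(y)=2e^{c_p}(\cos y-\cos d_p)$, and $t(y)\ge t(0)/2$ for $|y|\le d_p/2$. Now (a) and (b) follow with $b_p=e^{c_p}|\chi'(t(0))|$.

On the ball in (c) we have $|J'|\asymp|\sin y|$. Also $t(y)\ge e^{c_p}\lambda_p(x)|\sin y|/C$. So $e^{c_p}J-4$ maps this ball into $B(t(y),t(y)/2)$, where $|\chi'|\asymp|\chi'(t(y))|$. ∎

For $p=0$ put $\lambda_0=1$. Then (c) holds because $M_0=1$.

Part (a) and $D\ge1$ give
$$|\{\theta:M_n[\theta]\le m\}|\le C(n+1)m.\tag{7}$$
The function $\log M_n$ is harmonic. Since $\varphi_n$ is algebraic, its boundary singularities are logarithmic and finite in number. So it is the Poisson integral of its boundary values.

**Lemma 4.** Let $u=(1-s)e^{ix}$ with $0<s\le1$, and let $\ell=\log(3(n+1)R_n/s)$. The set of θ with $|\theta-x|\le C\ell s$ and $M_n[\theta]\le2M_n(u)$ has measure at least $s/(C\ell)$.

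*Proof.* Let ω be harmonic measure from $u$; its density is at most $C/s$. The function $X=\log(M_n[\theta]/M_n(u))$ has ω-mean zero. By (2) and (7), $\omega(X<-t)\le Ce^{2\ell-t}$. With $P=\omega(X\le\log2)$, this gives
$$(1-P)\log2\le\int X^+d\omega=\int X^-d\omega\le C\ell P+\tfrac14 .$$
So $P\ge1/(C\ell)$. For large $C'$, the set $|\theta-x|>C'\ell s$ carries at most half of this mass. ∎

Taking $s=1$ gives
$$\mathbb P\big(c_{n+1}\ge c(2R_n)^{-\alpha}\mid\mathcal F_n\big)\ge\frac1{C\log(3(n+1)R_n)}.\tag{8}$$
In particular $R_n\to\infty$ almost surely.

## 3. Proof of Theorem 2

Near an undisturbed tip, the capacity of a new particle has a tail of index $1/\alpha<1$. We show that the total capacity of all particles is controlled by what happens near such tips.

### A deterministic packing bound

**Lemma 5.** Let $I$ be a set of angles at time $n$, contained in an arc of length δ, with $cM_n[\cdot]^{-\alpha}\le h$ on $I$. Let $l\ge0$ and $s^2=2^{-l}h$. At most $C(l+1)^2(1+\delta/s)$ later particles attach at points of $I$ and have capacity in $(s^2/2,s^2]$.

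*Proof.* By subdividing, assume $\delta\le s$. For such a particle $j$, let $x^j_t$ be the trajectory of its attachment point, from step $n$ until particle $j$ starts to grow. On that time interval put
$$v_j(t)=2^{-1/2}\Big(1,\ \cot\frac{x^j_t-\xi_t}2\Big),$$
and put $v_j=0$ elsewhere. In $L^2(dt)$, $\|v_j\|^2$ is the logarithm of the screening factor at attachment. Hence $\|v_j\|^2\le l+1$.

The boundary flow satisfies
$$\frac d{dt}\log|e^{ix}-e^{ix'}|=-\frac12\Big(1+\cot\frac{x-\xi}2\cot\frac{x'-\xi}2\Big).$$
Call a pair $i<j$ *close* if their two points are at chordal distance at most $3s$ when particle $i$ starts. If the pair is not close, the identity gives $\langle v_i,v_j\rangle\le-\log3<-1$. If it is close, then by (1) particle $i$ contributes at least $1/10$ to $\|v_j\|^2$.

So each $j$ has at most $10(l+1)$ earlier close partners. Greedy colouring splits the particles into $10(l+1)+1$ classes without close pairs. A class of size $k$ satisfies $0\le\|\sum v_j\|^2\le k(l+1)-k(k-1)$, so $k\le l+2$. ∎

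### Shells around tips

Fix $q\in(\max(1/\alpha,1/2),1]$, $\gamma\in(0,1/\alpha)$ and a threshold $\varepsilon\ge c$. Constants do not depend on ε. Put
$$W(t)=\min(t^q,t^\gamma),\qquad V(t)=t^\gamma1_{t\ge1},\qquad t_n=cM_n^{-\alpha}/\varepsilon .$$
For $p\ge1$ and $k\ge0$, let $\ell_{p,k}=2^{-k}\min(d_p,\pi/2)$. The *shell* $(p,k)$ is the set $\ell_{p,k+1}<|x-\theta_p|\le\ell_{p,k}$. With $D_n=D_{p,n}(\theta_p)$, its reference length and reference capacity are
$$\delta_{p,k}(n)=\ell_{p,k}/D_n,\qquad h_{p,k}(n)=c(b_p\ell_{p,k}D_n)^{-\alpha}/\varepsilon .$$
We often omit the indices.

Each shell has a counter $U$, equal to $0$ at time $p$. At step $n+1$, let $r$ be the angular distance from $\theta_{n+1}$ to the current position of the tip of $p$. Put
$$v=A\delta(n)/r,\qquad z=\min\big(1,\log(D_{n+1}/D_n)\big),$$
where $A$ is a large absolute constant. Increase $U$ by $vz$ if $v<1$, and by $1$ otherwise. The shell *retires* at the first time $\tau_{p,k}$ at which $U\ge1$, and is *active* before then. For each $p\le n$, the shells active at time $n$ are those with $k\ge k_0$, for some finite $k_0$.

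While a shell is active, no particle has landed on the arc $|x-\theta_p|\le\ell_{p,k}$, and $D_{p,n}(x)/D_n\in[1/2,2]$ on that arc. We prove this by induction. The induction hypothesis puts the image of the arc within $2\delta$ of the tip. When $v<1$, differentiating the logarithm of (1) in $r$ shows that $\log(D_{p,n}(x)/D_n)$ changes by at most $C\delta z/r=Cvz/A$. The total change is therefore at most $C/A\le\log2$.

By Lemma 3(a), the image of an active shell thus has measure $\asymp\delta$, and on it
$$t_n\le Ch,\qquad\text{and}\qquad t_n\ge h/C\ \text{ if }k\ge1.\tag{9}$$

Give a shell the value $W(h(n))U(n)^2$ while it is active, and $W(h(\tau_{p,k}-1))/4$ after it retires. Let $Y_n$ be the sum of the values of all shells with $p\le n$.

**Lemma 6.** We have
$$\mathbb E[Y_{n+1}-Y_n\mid\mathcal F_n]\le C\,\mathbb E[V(c_{n+1}/\varepsilon)\mid\mathcal F_n].\tag{10}$$
If $\varepsilon=1$, or if $c_p\le\varepsilon$ for all $p<n$, then
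$$S_n:=\sum_{j\le n}W(c_j/\varepsilon)\le CY_n+C\varepsilon^{-q}c^{q-1/2}.\tag{11}$$

*Proof of (10).* Consider an active shell.

- If $v\ge1/2$, its value increases by at most $W(h)$.
- If $v<1/2$ and it retires, then $U\ge1/2$ beforehand, so its value does not increase.
- Otherwise $W(h)$ is multiplied by at most $1-\alpha\gamma z/2$. The increase is then at most $W(h)\,z\,(2Uv+v^2-\alpha\gamma U^2/2)\le CW(h)v^2$.

Integrating $\min(1,v^2)$ over $\theta_{n+1}$ bounds the expected increase by $C\delta W(h)$.

For fixed $p$ and $n$, we have $\delta\propto2^{-k}$ and $h\propto2^{\alpha k}$. Since $\alpha q>1>\alpha\gamma$, the terms $\delta W(h)$ increase geometrically while $h\le1$, and then decrease geometrically. Their sum over active $k$ is therefore comparable to the term of the first active $k\ge1$ with $h\ge C$. By (9), that term is at most $C\int V(t_n)$ over this shell. Summing over $p$ proves (10).

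*Proof of (11).* Particles attach to a shell only at or after its retirement. For a retired shell, write $h=h(\tau_{p,k}-1)$ and $\ell=\ell_{p,k}$. The hypothesis gives $\ell\le d_p\le C\sqrt\varepsilon$. By (9) and Lemma 5, the particles attached to this shell contribute to $S_n$ at most
$$C\sum_{l\ge0}(l+1)^2\,W(2^{-l}h)\Big(1+\frac{\ell}{\sqrt{\varepsilon2^{-l}h}}\Big).$$
If $h\ge1$, this is at most $CW(h)$, because $q>1/2$. If $h<1$, Young's inequality bounds it, for any $\eta>0$, by
$$Ch^q+C(\ell^2/\varepsilon)^{1/2}h^{q-1/2}\le C_\eta W(h)+\eta(\ell^2/\varepsilon)^q .$$
Also $\sum_k(\ell_{p,k}^2/\varepsilon)^q\le CW(c_p/\varepsilon)$. For small η, all shells together therefore contribute at most $CY_n+S_n/2$.

The remaining particles attach to the initial circle or to one of the sets $\pi/2<|x-\theta_p|<d_p$. Such a set is nonempty only if $c_p>\log2$, and on it $M_p\ge2b_p\sin d_p\ge R_p^{1/2}$. By Lemma 5 it contributes at most $C\varepsilon^{-q}(cR_p^{-\alpha/2})^{q-1/2}$. The same bound holds for the initial circle, with $R_0=1$. Since $R_p$ at least doubles at each such $p$, these bounds sum to at most $C\varepsilon^{-q}c^{q-1/2}$. ∎

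### The growth exponent

Take $\varepsilon=1$ and $\nu=\min(n,\tau(R))$. At most $1+\log R$ indices $j\le\nu$ have $c_j\ge1$. By (7), $\mathbb P(\max_{j\le n}c_j>t)\le Cn^2t^{-1/\alpha}$, so $\mathbb E\max_{j\le n}c_j^\gamma\le Cn^{2\alpha\gamma}$. Lemma 6 gives $\mathbb ES_\nu\le Cn^{2\alpha\gamma}(1+\log R)$.

On the other hand, (8) gives $\mathbb ES_\nu\ge c^qR^{-\alpha q}\,\mathbb E\nu/(C\log(3nR))$. Hence
$$\mathbb P(\tau(R)\ge n)\le C(R^\alpha/c)^q\,n^{2\alpha\gamma-1}\log^2(3nR).$$
Given $b>\max(1/\alpha,1/2)$, choose $q<b$, then choose γ small, and take $n=\lceil(R^\alpha/c)^b\rceil$. The right side is then bounded by a negative power of $R^\alpha/c$. This gives the bound on $n_T$. The Borel–Cantelli lemma along $R=2^j$ gives the bound on the exponent.

### Macroscopic particles

Take $q=1$, and let $A_1$ be a large constant. Let $\nu=\nu(\varepsilon)$ be the first $n$ at which one of the following happens:

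1. $c_n\ge\varepsilon/A_1$;
2. a shell retires with $h(n-1)\ge1$;
3. $h_{n,0}(n)\ge1$.

This time is nondecreasing in ε. Put $\pi_n=\mathbb P(c_{n+1}\ge\varepsilon/A_1\mid\mathcal F_n)$. Let $\mathcal A_\varepsilon$ be the event that $\nu<\infty$ and case 1 holds at time ν. Then $\mathbb E\sum_{n<\nu}\pi_n=\mathbb P(\mathcal A_\varepsilon)\le1$.

Let $n<\nu$. Outside the active shells we have $t_n\le C$. For each $p$, the first active shell with $h\ge1$ has $k\ge1$ and $h\le2^\alpha$. By (9), $t_n\ge1/A_1$ on that shell. The integral of $t_n^\gamma$ over it and all smaller shells is at most $C$ times its measure. Therefore
$$\int t_n^\gamma\,1\{t_n\ge1/A_1\}\,d\theta\le C\pi_n\qquad(n<\nu).\tag{12}$$

If case 3 occurs at time $n+1$, Lemma 3(b) gives $t_n\ge1/C$ at some point of the radius ending at $e^{i\theta_{n+1}}$. For large $A_1$, the Poisson integral of $\log^+(A_1t_n)$ is at least $1$ at that point. The weak (1,1) inequality for the radial maximal function, followed by (12), bounds the conditional probability of this by
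$$C\int\log^+(A_1t_n)\,d\theta\le C\pi_n .$$

Let $Z_n=Y_n+1\{\text{case 1 or 3 has occurred by time }n\}$. By (10) and (12),
$$\mathbb E[Z_{n+1}-Z_n\mid\mathcal F_n]\le C\pi_n\quad(n<\nu),\qquad Z_0=0,\qquad Z_\nu\ge1/4.\tag{13}$$
Combining this with (11) gives
$$\mathbb E\sum_{j<\nu}c_j\le C(\varepsilon+\sqrt c).\tag{14}$$
Since $R_n\to\infty$, it follows that $\nu<\infty$ almost surely.

Now let $c\le\varepsilon'\le\varepsilon$ and $\nu'=\nu(\varepsilon')$. Applying (12) at threshold $\varepsilon'$ gives $\mathbb E(c_{\nu'}/\varepsilon')^\gamma\le C$. So, at threshold ε,
$$\mathbb EZ_{\nu'}\le C\,\mathbb P(c_{\nu'}\ge\varepsilon/A_1)\le C(\varepsilon'/\varepsilon)^\gamma .$$
For $E\in\mathcal F_{\nu'}$, applying (13) between $\nu'$ and ν yields
$$\tfrac14\mathbb P(E)\le C(\varepsilon'/\varepsilon)^\gamma+C\,\mathbb P(E\cap\mathcal A_\varepsilon).$$
Iterate this with $\varepsilon_i=\varepsilon_0H^i$, where $\varepsilon_0\ge c$ and $H>1$. We get
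$$\mathbb P(\text{none of }\mathcal A_{\varepsilon_1},\dots,\mathcal A_{\varepsilon_k}\text{ occurs})\le(1-1/C)^k+CH^{-\gamma}.$$

Taking $\varepsilon_0=1$ and letting $k,H\to\infty$ proves $\sup c_n=\infty$ almost surely. For part (b), first choose $k,H$ large and then $\varepsilon_0$ small. By (14), $\mathbb P(\nu(\varepsilon_k)>n_T)\le C(\varepsilon_k+\sqrt c)/T$. So for small $c$, with probability close to one, some $n\le n_T$ has $c_n\ge\varepsilon_0/A_1$. This proves Theorem 2. ∎

## 4. Proof of Theorem 1

We first show that, at every scale well above the local particle size, a single particle of that scale is unlikely. We then prove by induction on scales that the cluster cannot cross a disc quickly.

Fix $0<\alpha<1$ and $R\ge1$, and assume that $N=R^\alpha/c$ is large. Set
$$L=\log N,\qquad\Lambda=e^{\sqrt L},\qquad A=10+\frac{10}\alpha,\qquad\beta=\frac2{2+\alpha},\qquad\kappa=\frac1\alpha-\frac3{2+\alpha}>0 .$$
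Write $X\lessapprox Y$ if $X\le\Lambda^CY$. Let $\mathcal L$ be the set of points of the lattice $N^{-A}\mathbb Z^2$ with $R\le|\zeta|\le101R$. For a given ζ, write $u_n=\varphi_n^{-1}(\zeta)$.

### A capacity budget

Put $\sigma(a)=(ca^\alpha)^{1/(2+\alpha)}$. Call $(x,s)$ *ripe* at time $n$ if $cM_n((1-s)e^{ix})^{-\alpha}\ge s^2$. Equivalently, $s\le\sigma(a_n((1-s)e^{ix}))$.

Suppose that $(x,s)$ is ripe, $N^{-A}\le s\le1$, $n<N^2$ and $R_n<16R$. Lemma 4 gives
$$\mathbb P\big(|\theta_{n+1}-x|\le CLs,\ c_{n+1}\ge s^2/2\mid\mathcal F_n\big)\ge s/(CL).\tag{15}$$

Let $s_p$ be the largest dyadic $s\in[N^{-A},1]$ such that $(\theta_p,s)$ is ripe at time $p-1$, or $0$ if there is none. Put
$$X_p=|e^{i\theta_p}-u_{p-1}|,\qquad w_p(\zeta)=\min\big(1,(c_p+s_p^2)/X_p^2\big).$$
Let $n_*$ be the first $n$ such that $n\ge N^2$, or $R_n\ge16R$, or some $\zeta\in\mathcal L$ has $G_n(\zeta)\ge N^{-A}$ and $\sum_{p\le n}w_p(\zeta)>\Lambda$.

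**Lemma 7.** With probability at least $1-1/N$, we have $n_*=\tau(16R)\le NL^3$.

*Proof.* We only consider times up to $\min(N^2,\tau(16R))$. By (8), each step adds at least $1/(32N)$ to $\log R_n$ with conditional probability at least $1/(CL)$. Since $\log(16R)\le CL$, a Chernoff bound gives $\tau(16R)\le NL^3$, except with probability $e^{-N}$.

Fix ζ. Put $w_p'=\min(1,c_p/X_p^2)$ and $w_p''=\min(1,s_p^2/X_p^2)$. Along the Loewner flow, with $X=|e^{i\xi}-u|$, we have
$$\frac d{dt}\log\frac{|u|^2}{1-|u|^2}=\frac2{X^2}.$$
While one particle grows, $|\dot u|\le2/X$, so $|dX^2/dt|\le4$. Particle $p$ therefore increases the logarithm by at least $\frac12\log(1+4c_p/X_p^2)$. It follows that $\sum_{p\le n}w_p'\le CL$ as long as $G_n(\zeta)\ge N^{-A}$.

For dyadic $s$, the weight $\min(1,s^2/|e^{ix}-u_{p-1}|^2)$ changes by a factor at most $CL^2$ when $x$ moves by $CLs$. By (15) and Fubini's theorem, its integral over ripe $x$ is at most $CL^4$ times its integral over $\{cM_{p-1}[\cdot]^{-\alpha}\ge s^2/2\}$. Summing over $s$ gives
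$$\mathbb E[w_p''\mid\mathcal F_{p-1}]\le CL^5\,\mathbb E[w_p'\mid\mathcal F_{p-1}].$$
Since $e^{x-y}\le1+2x-y/2$ on $[0,1]^2$, the process $\exp\sum_{p\le n}\big(w_p''/(4CL^5)-w_p'\big)$ is a supermartingale. It ever exceeds $e^{L^2}$ with probability at most $e^{-L^2}$. Otherwise $\sum w_p\le CL^7<\Lambda$. A union bound over the at most $N^C$ points of $\mathcal L$ finishes the proof. ∎

### Large particles are rare

For a point $x$ of particle $p$, write $\lambda=\lambda_p(x)$, $a=\lambda/M_p[x]$ and $v=(1-\eta_0\lambda/2)e^{ix}$. By Lemma 3(c), $a\asymp a_p(v)$.

**Lemma 8.** Let $D=D_{p,n}(x)$. If $\lambda/D\le s\le1/2$, then $a_n((1-s)e^{ix_n})\ge a/(CD^2)$.

*Proof.* Use the notation of (6), with $u=(1-s)e^{ix_n}$. The chain rule and (6) give
$$sM_n(u)\le C\frac{\psi^\#}{|w|^2}(1-|w|)M_p(w),\qquad \frac{|e^{ix}-w|^2}{1-|w|}\le2Ds\sqrt{\psi^\#}.$$
Also $\psi^\#\le C|w|$. This is clear if $|w|\ge1/2$. Otherwise it follows from Koebe's quarter theorem, since ψ omits $0$ on $B(u,s)$.

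If $|w-e^{ix}|<\eta_0\lambda$, then $|w|\ge1/2$, $1-|w|\le2Ds$ and $M_p(w)\le C\lambda/a\le CDs/a$.

Otherwise $|1-\bar wv|\le2|w-e^{ix}|$, and (3) gives
$$(1-|w|)M_p(w)\le\frac{C|w-e^{ix}|^4}{a(1-|w|)^2}\le\frac{CD^2s^2\psi^\#}a .$$
In both cases $sM_n(u)\le CD^2s^2/a$. ∎

The following quantity records the relevant history of a point ζ:
$$\Gamma_n(\zeta)=\max_{k\le n}\ \max_{0\le t\le1}\ \frac{R_k}{R\,M_k(tu_k)}.$$

**Lemma 9.** Fix a constant $B_0$. Let $n_0\ge\tau(R)$ be a stopping time. Let $\zeta\in\mathcal L$, $g\in[N^{-2/\alpha},1]$ and $\rho\in(0,R]$ be $\mathcal F_{n_0}$-measurable. Put $\mu=g/\rho$ and $Q=g^2/(c\mu^\alpha)$. Call a time $n\in[n_0,n_*)$ *regular* if
$$g\le G_n(\zeta)\le\Lambda^3g,\qquad\operatorname{dist}(\zeta,K_n)\le\Lambda\rho,\qquad\Gamma_n(\zeta)\le\Lambda^{B_0}\mu .$$
Then, for $0<\delta\le1$,
$$\mathbb P\big(\exists\text{ regular }n:\ |e^{i\theta_{n+1}}-u_n|\le\Lambda^7g,\ c_{n+1}\ge\delta g^2\ \big|\ \mathcal F_{n_0}\big)\lessapprox\delta^{-1/\alpha}Q^{-\kappa}.\tag{16}$$

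One should think of $Q$ as the number of typical particles needed to fill $B(\zeta,\rho)$.

*Proof.* We may assume $\delta^{-1/\alpha}Q^{-\kappa}\le\Lambda^{-C'}$ for as large a constant $C'$ as we wish. Note that $Q\le N$. Put $m=(\delta Q)^{-1/\alpha}/\mu$, so that $cm^{-\alpha}=\delta g^2$.

Call a point $x$ of particle $p\le n$ *dangerous at time $n$* if $n$ is regular, $|e^{ix_n}-u_n|\le\Lambda^7g$ and $M_n[x_n]\le m$. By a change of variables, the probability in (16) is at most the conditional expectation of
$$\sum_p\int\sum_nD_{p,n}(x)^{-1}\,1\{x\text{ dangerous at }n\}\,dx.\tag{17}$$
Points with $\lambda<N^{-A}$ contribute at most $CN^{4-A}\le Q^{-\kappa}$, so we discard them.

*Step 1: geometry of a dangerous point.* Put $X=|e^{ix}-u_p|$ and $\varrho=R_p/R\le16$. Then $X\ge1-|u_p|\ge g/2$. By (2), $|u_p|\le4\varrho$.

If $X<\eta_0\lambda$, then $\varrho\ge1/8$. Lemma 3(c) and the bound on Γ then give $1/M_p[x]\lessapprox\mu$. This contradicts $M_p[x]\le m$. Hence $\lambda\le CX$. Apply (3) to $v$ and the point $u\in[0,u_p]$ with $1-|u|=\min(1,X)$. This gives
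$$a\lessapprox\mu X/\varrho.\tag{18}$$

Next apply (6) at $u_n$, where
$$\psi^\#=\frac{(1-|u_n|^2)|\varphi_n'(u_n)|}{(1-|u_p|^2)|\varphi_p'(u_p)|}.$$
By (2), $|u_n|\ge1/C$, so Koebe's quarter theorem bounds the numerator by $C\Lambda\rho$. Also $1/|\varphi_p'(u_p)|=|u_p|^2/M_p(u_p)\lessapprox\mu\varrho$. Therefore
$$D^{-2}\lessapprox\frac{\varrho g^3(1-|u_p|)}{X^4}\le\varrho(g/X)^3 .$$
So at every dangerous time
$$a/D^2\le\bar a:=\Lambda^Ca\varrho(g/X)^3,\qquad\text{and, by (18),}\quad\bar a\lessapprox\mu g.\tag{19}$$

We may thus restrict (17) to points satisfying $p<n_*$, $G_p(\zeta)\ge g$ and (18). These conditions and the value $\bar a$ are known at time $\max(p,n_0)$.

*Step 2: a dangerous point is soon screened.* At a dangerous time,
$$\lambda/D=M_n[x_n]\,a/D^2\le ma/D^2 .$$
For dyadic $b\le2\bar a$, consider the dangerous times with $a/D^2\in(b/2,b]$. Put $s=\eta\sigma(b)$, where η is a small constant. We have
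$$\sigma(\mu g)=gQ^{-\beta/2},\qquad \frac{m\mu g}{\sigma(\mu g)}=\delta^{-1/\alpha}Q^{-\kappa-\beta},\qquad\frac b{\sigma(b)}\propto b^\beta .$$
For large $C'$, these identities and (19) give $\lambda/D\le mb\le s\le1/2$. By Lemma 8, $(x_n,s)$ is ripe.

By (15) and (1), at each such time $\log D$ increases by at least $1/(CL^2)$ with conditional probability at least $s/(CL)$. So the expected number of such times is at most $CL^3/s$. This bound also holds when $s<N^{-A}$, since $n<N^2$.

Sum over $b$, using $D^{-1}\le mb/\lambda$. Given $\mathcal F_{\max(p,n_0)}$, the inner sum in (17) has expectation
$$\lessapprox\frac{m\bar a}{\lambda\sigma(\bar a)}=\frac1\lambda\,\delta^{-1/\alpha}Q^{-\kappa-\beta}\Big(\frac{\bar a}{\mu g}\Big)^\beta.\tag{20}$$

*Step 3: summing over particles.* Apply (18) to the factor $a^{(1-\alpha)\beta}$ of $\bar a^\beta$. Since $(2+\alpha)\beta=2$,
$$\Big(\frac{\bar a}{\mu g}\Big)^\beta\lessapprox\Big(\frac a{\mu g}\Big)^{\alpha\beta}\Big(\frac gX\Big)^2=Q^\beta\,\frac{\sigma(a)^2}{X^2}.$$
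The left side is also $\lessapprox1$, by (19). So (20) is
$$\lessapprox\lambda^{-1}\delta^{-1/\alpha}Q^{-\kappa}\min(1,\sigma(a)^2/X^2).$$

We claim that $\min(1,\sigma(a)^2/X^2)\le Cw_p+N^{-3}$ for $p\ge1$. We may assume that $w_p$ is small. Then $d_p$ and $|u_p-u_{p-1}|$ are small compared with $X_p$, so $X\asymp X_p$. Lemma 3(a) gives $a\le C/b_p$. By Lemma 3(b), $(\theta_p,s)$ is then ripe at time $p-1$ whenever $Cd_p\le s\le\min(1,\sigma(a)/C)$. Hence $\min(1,\sigma(a))\le C(d_p+s_p+N^{-A})$, which proves the claim.

Finally, $\int_{\lambda\ge N^{-A}}dx/\lambda\le CL$ for each particle. The definition of $n_*$ gives $\sum w_p\le\Lambda$ over the relevant $p$. This proves (16). ∎

### Crossing a disc takes time

Let $j_*=\lceil\sqrt L/\alpha\rceil$, and let $\rho_j=R\Lambda^{-j}$ for $1\le j\le j_*$. Let $C_1$ be a large absolute constant, and let $B=B(\alpha)$ be chosen large afterwards. Note that $C_1^{j_*}\lessapprox1$. Define
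$$T_j(g)=\Lambda^{-B}C_1^{\,j-j_*}g^{1-\alpha}\rho_j^\alpha/c .$$

A *trial of level $j$* consists of a stopping time $n_0\ge\tau(R)$ and $\mathcal F_{n_0}$-measurable $\zeta\in\mathcal L$ and $g$. We allow $n_0=\infty$, meaning that the trial is not started. Write $\rho=\rho_j$ and $r_k=\operatorname{dist}(\zeta,K_k)$. We require
$$R+3\rho\le|\zeta|\le10R-3\rho,\qquad(30\Lambda)^{-j}\le g\le1,\qquad r_{n_0}\ge4\rho,\qquad G_{n_0}(\zeta)\le\Lambda^3g .$$
The trial *fails at time $n$* if $n-n_0\le T_j(g)$, $r_n\le\rho$, and every $k\in[n_0,n)$ satisfies
$$k<n_*,\qquad G_k(\zeta)\ge g,\qquad\Gamma_k(\zeta)\le\Lambda^9C_1^jg/\rho,\qquad r_k-r_{k+1}\le\rho/\Lambda.\tag{21}$$

**Lemma 10.** Given $\mathcal F_{n_0}$, a trial fails with probability at most $\Lambda^{-2}$.

*Proof.* We use downward induction on $j$. Define μ and $Q$ as in Lemma 9. Then $g\ge N^{-2/\alpha}$ and $T_j(g)\le\Lambda^{-B}Q/g$.

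*The case $Q\le\Lambda^{B-6}$.* This includes $j=j_*$, where $Q\le1$. While $G_k(\zeta)\ge g$, integrating (5) over $\theta_{k+1}$ gives
$$\mathbb E[1-r_{k+1}/r_k\mid\mathcal F_k]\le CL\Lambda^3g .$$
Failure requires these relative decrements to sum to at least $3/4$ within $\Lambda^{-6}/g$ steps. By Markov's inequality, this has probability at most $CL\Lambda^{-3}\le\Lambda^{-2}$.

*The case $Q>\Lambda^{B-6}$.* Let $\mathcal H$ be the event in (16) with $\delta=\Lambda^{-7}$, where $B_0$ is chosen so that $\Lambda^{B_0}\ge\Lambda^9C_1^{j_*}$. Since $B_0$ does not depend on $B$, we can choose $B$ so that $\mathcal H$ has conditional probability at most $\Lambda^{-2}/2$.

Put $\rho'=\rho/\Lambda$ and $I=\lfloor\Lambda/10\rfloor$. For $0\le i\le I$, let $\nu_i$ be the first $k\ge n_0$ with $r_k\le2\rho-10i\rho'$.

Suppose that $i<I$, $r_{\nu_i}\ge\rho$ and $G_{\nu_i}(\zeta)\ge g$. Choose at most $C\Lambda$ lattice points $\zeta'$ such that:

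- each satisfies $\big||\zeta'-\zeta|-(r_{\nu_i}-5\rho')\big|\le\rho'/10$;
- the balls $B(\zeta',\rho')$ cover the circle of radius $r_{\nu_i}-4.5\rho'$ about ζ.

At each $\zeta'$, start a trial of level $j+1$ at time $\nu_i$, with parameter $g_i=G_{\nu_i}(\zeta)/(30\Lambda)$. Its requirements follow from (2) and (4).

Let $E_i$ be the event that one of these trials fails at or before time $\nu_{i+1}$. Then $E_i\in\mathcal F_{\nu_{i+1}}$. By induction, $\mathbb P(E_i\mid\mathcal F_{\nu_i})\le C/\Lambda$. So the probability that at least $I/2$ of these events occur is at most $2^I(C/\Lambda)^{I/2}\le\Lambda^{-2}/2$.

It remains to show that if the original trial fails and $\mathcal H$ does not occur, then at least $I/2$ of the $E_i$ occur.

In that situation, (21) gives $\nu_0<\dots<\nu_I\le n$, and all the new trials are started. Call $i$ *good* if $\nu_{i+1}-\nu_i\le T_{j+1}(g_i)$ and $G_k(\zeta)\ge G_{\nu_i}(\zeta)/2$ for all $k<\nu_{i+1}$. Since
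$$T_{j+1}(g_i)\ge\frac{C_1}{30\Lambda}\,T_j(g),$$
at most $30\Lambda/C_1$ indices violate the first condition. Since $G_k(\zeta)$ decreases within $[g,\Lambda^3g]$, at most $3\log_2\Lambda$ violate the second. So at least $I/2$ indices are good.

Fix a good $i$. Let $n'$ be the first time the cluster comes within $\rho'$ of one of its chosen points, say $\zeta'$. The cluster is connected, so before time $n'$ it misses $B(\zeta,r_{\nu_i}-4.5\rho')$. In particular $n'\le\nu_{i+1}$, and (4) applies with $t=1/(5\Lambda)$ for all $k<n'$. We verify (21) for $\zeta'$ at level $j+1$. Write $u_k'=\varphi_k^{-1}(\zeta')$ and $y=1-|u_k|$.

*Green function.* By (4), $G_k(\zeta')\ge G_k(\zeta)/(10\Lambda)\ge g_i$.

*History.* For $k\le n_0$, the points $u_k,u_k'$ are at bounded hyperbolic distance, since $r_k\ge4\rho$. By the Schwarz–Pick lemma, so are $tu_k,tu_k'$ for every $t\in[0,1]$. For $n_0<k<n'$ the same holds when $1-t\ge\Lambda y$, since $|u_k-u_k'|\le C\Lambda y$. In these cases $M_k(tu_k')\asymp M_k(tu_k)$, by (3).

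If $n_0<k<n'$ and $1-t<\Lambda y$, then (3), (4) and the Schwarz lemma for $\varphi_k^{-1}$ on $B(\zeta,r_k)$ give
$$\frac1{M_k(tu_k')}\le\frac{C\Lambda^5}{M_k(u_k)}\le\frac{C\Lambda^5y}{r_k}\le C\Lambda^8\mu .$$
Since $g_i/\rho'\ge\mu/30$, we conclude that
$$\Gamma_k(\zeta')\le C\Lambda^9C_1^j\mu\le\Lambda^9C_1^{j+1}g_i/\rho'.$$

*Step size.* Suppose the distance from $\zeta'$ to the cluster drops by more than $\rho'/\Lambda$ at step $k+1$, where $\nu_i\le k<n'$. That distance is at most $4\rho$, so (5) applies at $\zeta'$ with $t=1/(4\Lambda^2)$. By (4), we have $g/(C\Lambda)\le1-|u_k'|\le C\Lambda^4g$ and $|u_k-u'_k|\le C\Lambda^4g$. Hence $|e^{i\theta_{k+1}}-u_k|\le\Lambda^7g$ and $c_{k+1}\ge\Lambda^{-7}g^2$. The time $k$ is regular, so $\mathcal H$ occurs. This is a contradiction.

So the trial at $\zeta'$ fails at time $n'$, and $E_i$ occurs. ∎

### Conclusion

Put $\kappa_0=\alpha\kappa/2=(1-\alpha)/(2+\alpha)$.

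**Proposition 11.** With probability at least $1-C/\Lambda$, we have $\tau(16R)\le NL^3$ and, if $R_{\tau(R)}<2R$, also:

(i) $c_n\le N^{-\kappa_0}$ for $\tau(R)<n\le\tau(16R)$;

(ii) $\operatorname{rad}_n\le\operatorname{rad}_{\tau(R)}+5R/\Lambda$ for $n\le\tau(R)+N\Lambda^{-C}$.

*Proof.* Discard the exceptional event of Lemma 7, and put $n_0=\tau(R)$.

For (i), apply Lemma 9 with $|\zeta|\ge100R$, $g=1/4$, $\rho=R$ and $\delta=N^{-\kappa_0}$. By (2), every $n\in[n_0,n_*)$ is regular. The condition on the angle is automatic, and $Q\asymp N$. So (i) fails with probability $\lessapprox N^{-\kappa/2}$.

For (ii), put $r=\operatorname{rad}_{n_0}\in[R,8R]$. Choose at most $C\Lambda$ lattice points with $\big||\zeta|-(r+5\rho_1)\big|\le\rho_1/10$, whose $\rho_1$-balls cover the circle $|z|=r+4.5\rho_1$. Start a trial of level $1$ at each, with $g=1/(30\Lambda)$. By Lemma 10, none fails, except with probability $C/\Lambda$.

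Until the cluster comes within $\rho_1$ of a chosen point, it stays inside that circle. During this time $k<n_*$, and (2) gives $G_k(\zeta)\ge g$ and $\Gamma_k(\zeta)\le C\Lambda/R$. By (5), a violation of the last condition in (21) would force $c_{k+1}\ge\Lambda^{-7}$, which (i) excludes. So reaching the circle takes more than $T_1(g)\ge N\Lambda^{-C}$ steps. ∎

*Proof of Theorem 1.* For (a), take $R=2^j$. The error probabilities in Proposition 11 are summable in $j$, so almost surely its conclusions hold for all large $j$. Since $R_n\to\infty$, the condition $R_{\tau(R)}<2R$ holds for infinitely many $j$. By (i), it then holds for all large $j$.

Let $n$ be large, with $R\le R_n<2R$. Then $n<\tau(16R)\le NL^3$, and $c_{n+1}\le N^{-\kappa_0}$. Applying (ii) at $R/16$ gives $n\ge N\Lambda^{-C}$. Since $N=R^\alpha/c$ and $\kappa_0>(1-\alpha)/3$, these three bounds prove (a).

For (b), apply Proposition 11 to the finitely many dyadic $R\in[1,e^T]$, starting from $R_0=\operatorname{rad}_0=1$. Its first assertion bounds $n_T$ from above. Part (i) bounds the particle capacities. Part (ii), with $R=1$, bounds $n_T$ from below. ∎
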